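\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Rem}{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Sharp fronts formed in finite time by incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}

We construct smooth solutions of the 2D inviscid Boussinesq equations whose temperature develops, in finite time, a jump discontinuity along an entire line. The fluid starts at rest, the temperature is exactly convected, and the velocity stays continuous. There is an external force, which is $C^\infty$ up to the singular time and as small as we please. The same construction produces a vortex sheet for 3D Euler and a current sheet for 3D ideal magnetohydrodynamics.

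\section{Introduction}

We ask whether a smooth scalar, convected by an incompressible flow that it drives, can become discontinuous across a whole curve in finite time. The scalar $\theta(x,y,t)$ and the stream function $\psi(x,y,t)$ obey
\begin{equation}\label{conv}
D\theta=0,\qquad D=\partial_t+u\partial_x+v\partial_y,\qquad (u,v)=(-\psi_y,\psi_x),
\end{equation}
together with a momentum equation.

The question comes from simulations and from plasma physics. For Boussinesq, Pumir-Siggia~\cite{PS} reported that the temperature layer on top of a rising bubble collapses in finite time. E-Shu~\cite{ES} repeated the computation and saw only exponential thinning. In magnetohydrodynamics (MHD) the corresponding object is a current sheet, across which the tangential magnetic field jumps. (See Parker~\cite{Pa}.) For Euler it is a vortex sheet.

We treat three systems. In each one, $U$ is a divergence-free velocity and $\mathbf f$ is an external force.

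\medskip
\noindent\textbf{Boussinesq}, on $\R^2/\Z^2$:
\[
(\partial_t+U\cdot\nabla)U+\nabla p=\theta e_2+\mathbf f,\qquad (\partial_t+U\cdot\nabla)\theta=0.
\]
\textbf{Euler}, on $\R^2\times\R/\Z$:
\[
(\partial_t+U\cdot\nabla)U+\nabla p=\mathbf f.
\]
\textbf{MHD}, on $\R^2\times\R/\Z$, with a divergence-free magnetic field $B$:
\[
(\partial_t+U\cdot\nabla)U+\nabla p=B\cdot\nabla B+\mathbf f,\qquad (\partial_t+U\cdot\nabla)B=B\cdot\nabla U.
\]

\section{Criteria}

A singularity of any kind requires first derivatives to grow at a non-integrable rate. (See Beale-Kato-Majda~\cite{BKM} for Euler, \cite{ES} for Boussinesq, and Caflisch-Klapper-Steele~\cite{CKS} for MHD.) For fronts there is a more demanding test, due to C\'ordoba-Fefferman~\cite{CF}. Suppose that two graphs move with the fluid and collapse onto each other at every point of an interval. Then the maximum of the velocity between them is not integrable in time.

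Singularities are now known for all three systems.

For \textbf{Boussinesq}, see Chen-Hou~\cite{CH} for smooth data at a boundary, and Elgindi-Pasqualotto~\cite{EP} for $C^{1,\alpha}$ data in the plane. C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa~\cite{CLM} used a $C^{1,\alpha}$ force, and Alp\"oge-Buckmaster~\cite{AB} used smooth forces in both equations. Chen-Hou-Xiang~\cite{CHX} removed the force.

For \textbf{Euler}, blow-up from smooth data without a force is proved in \cite{OAI}, by Alp\"oge-Buckmaster-Coiculescu~\cite{ABC}, and with axial symmetry by Shao-Wei-Zhang~\cite{SWZ}.

For \textbf{MHD}, Dai-Yang~\cite{DY} make the current blow up on a circle, without a force. Their fields remain in $C^\alpha$ for every $\alpha<1$.

These theorems assert that a derivative becomes unbounded. As far as we know, no earlier work produces a jump along a curve or a surface from smooth data, with or without a smooth force. Theorem~\ref{main} does this for each of the three systems. The solution starts from a smooth steady state, and the force is smooth, small, and acts on the momentum only. We do not know how to remove it.

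The velocity in our solutions is bounded. So the test of \cite{CF}, which excludes the collapse of graphs over a whole interval, does not exclude a jump of the scalar along a whole line. The fluid between two level curves leaves through thin jets, which become dense along the front.

We use several ideas from elsewhere.
\begin{itemize}
\item Seeding an instability with a smooth force, which also absorbs errors of infinite order, comes from C\'ordoba and Mart\'inez-Zoroa~\cite{CM}; see also \cite{AB}.
\item Describing a thin flow by a measure on trajectories is due to Brenier~\cite{B1,B2}. So is the use of prescribed final positions together with a one-sided bound on the pressure Hessian, which is central in \cite{OAI,ABC}.
\item Thin updrafts balanced by slow subsidence are the standard picture of convection in meteorology~\cite{AS}. Related Boussinesq solutions of infinite energy, with $\theta$ linear in $y$, are studied by Sarria-Wu~\cite{SW}.
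\item The refinement of the jets toward the front resembles the branching of Kohn-M\"uller~\cite{KM}.
\end{itemize}
The proof does not rely on any of the blow-up theorems above.

\section{Sharp Fronts}

Let $x\in\R/\Z$. The three systems reduce to (\ref{conv}) together with
\begin{equation}\label{model}
Du=-p_x,\qquad D^2R=g\theta-p_y/R'+f,
\end{equation}
where $R(y)$ and $g(y)$ are smooth, $R'>0$ and $g>0$.

For Boussinesq take $R=y$ and $g=1$. For the other two, take axisymmetric fields and a radial force. Then $x$ is the axial coordinate and $R=\sqrt{1+2y}$ is the distance to the axis, so the meridional flow preserves $dx\,dy$. For Euler the swirl velocity is $\sqrt{3+\theta}/R$, and $g=R^{-3}$. For MHD there is no swirl, $B$ is azimuthal with strength $R\sqrt{3-\theta}$, and $g=R$. In both cases the constant $3$ contributes a function of $R$, which goes into the pressure.

Consider a solution that is smooth for $t<T$. We say that it forms a \textbf{jump front} at time $T$ if $(u,v)$ extends continuously to $t=T$, if $u,v,\theta$ extend smoothly to $t=T$ away from $y=0$, and if
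\begin{equation}\label{jump}
\lim_{y\to0^{\pm}}\theta(x,y,T)=\mp1\qquad\mbox{for almost every }x .
\end{equation}
For Euler, (\ref{jump}) says that the tangential velocity jumps from $2$ to $\sqrt2$ across the cylinder $R=1$. For MHD the tangential magnetic field jumps from $\sqrt2$ to $2$.

Here is a guide to the construction. Most of the fluid lies in horizontal layers, warm below cold. A particle that is displaced very slightly accelerates away from its layer. We let such particles leave in thin vertical jets, going alternately up and down. The layers lose mass, so they thin, and the instability becomes faster. It soon becomes fast enough for a force of infinitely small order to start new jets at a much finer spacing.

Sections~\ref{sec:traj} and~\ref{sec:jets} build one jet in a pressure that depends only on $(y,t)$. Section~\ref{sec:pres} corrects the pressure to all orders. Section~\ref{sec:match} chooses the motion of the layers so that neighboring jets fit together, and Section~\ref{sec:front} glues them.

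\section{Scales}

From now on $T=0$ and $t\le0$. The layer where $\theta=-z$ will be at height $m(z,t)$. At time $0$ its height is the odd function $m_\infty(z)$ with
\[
m_\infty'=j_\infty,\qquad j_\infty(z)=e^{-2/(|z|-1)}\ \ (|z|>1),\qquad j_\infty(z)=0\ \ (|z|\le1).
\]
Thus all the layers $|z|\le1$ end at $y=0$. Define $\nu(z,t)$ and three sizes by
\[
e^{-\nu^2}=|t|+\sqrt{j_\infty(z)},\qquad L=e^{-\nu^4},\qquad \ell_0=e^{-\nu^{9/2}},\qquad H=j_\infty+L .
\]
The singular set is $\nu=\infty$, and all our statements concern large $\nu$.

We write $a\lesssim a'$ if $|a|\le C_\epsilon L^{-\epsilon}a'$ for every $\epsilon>0$. For positive quantities, $a\approx a'$ means $a\lesssim a'\lesssim a$. We write $a=\cO(a')$ if $a$ \emph{and each of its partial derivatives} is $\lesssim a'$. A function is \textbf{flat} if it is $\cO(L^N)$ for all $N$. For example $\nu=\cO(1)$, $H=\cO(H)$, $e^{C\nu^3}\approx1$, and $\ell_0$ is flat.

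We often meet a series whose terms have orders tending to infinity. We cut off its $n$-th term to $\nu\ge\nu_n$, with $\nu_n$ growing so fast that each tail has the order of its first term. This is Borel's argument, and we call the result an \textbf{asymptotic sum}.

A \textbf{profile} is a smooth function $m(z,t)$ such that
\begin{equation}\label{profile}
m(z,0)=m_\infty(z),\qquad m-m_\infty=\cO(L),\qquad L\lesssim j:=m_z .
\end{equation}
Then $j\approx H$. One profile is $m_\infty+zL(0,t)$. We use the \textbf{level} $z$, defined by $y=m(z,t)$, as the vertical coordinate.

Put $J=\partial_zR(m)$, and define $A(y,t)$ by $A(m,t)=\partial_t^2R(m)+g(m)z$. In the pressure $-\int AR'\,dy$, a particle with $\theta=-\sigma$ obeys
\begin{equation}\label{ode}
\frac{d^2}{dt^2}R(y)=A(y,t)-g(y)\sigma .
\end{equation}
One solution is $z\equiv\sigma$. The derivative of the right side with respect to $R$ is
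\begin{equation}\label{G}
G=\frac{g+J_{tt}}{J}+\frac{g'}{R'}(z-\sigma)=\frac{g(0)+o(1)}{J}>0 .
\end{equation}

Suppose two profiles differ by $\cO(L^{1+\kappa})$, with $\kappa\ge0$. The segment joining them consists of profiles. We write $\delta$ for the derivative along that segment.

\section{Trajectories}\label{sec:traj}

Fix a profile. A rising particle has a \textbf{label} $(\sigma,\lambda)$, where $-\sigma$ is its temperature and $z_*=\sigma+e^\lambda$ is its level at time $0$. We require
\[
\sigma>-1,\qquad z_*>1,\qquad \lambda\ge-7\nu_*^5,\qquad\mbox{where }\nu_*=\nu(z_*,0)=(z_*-1)^{-1/2}.
\]

\begin{Lm}\label{traj}
For each label with $\nu_*$ large, (\ref{ode}) has a solution
\[
z=\sigma+e^r,\qquad t=\tau(\sigma,\lambda,r),\qquad -7\nu_*^5\le r\le\lambda,
\]
with $\tau=0$ at $r=\lambda$. Along it
\begin{equation}\label{window}
|\nu-\nu_*|\le C\nu_*^{-1}\log\nu_* .
\end{equation}
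Moreover
\begin{gather*}
\tau=\cO(1),\qquad -\tau_\lambda\approx1,\qquad \tau_r=\cO(\sqrt H),\qquad \tau_r\approx\sqrt H,\\
\delta\tau=\cO(L^{\kappa+1/4}),\qquad \delta\tau_r=\cO(L^\kappa\sqrt H).
\end{gather*}
For $r\le-\nu_*^5$ we have $\tau_r=(1+o(1))\sqrt{J/g}$.
\end{Lm}
Proof: Equation (\ref{ode}) reads $\frac{d}{dt}(J\dot z)+J_t\dot z=g(y)(z-\sigma)$. With $J\dot z=e^r\sqrt P$ it becomes
\[
P_r+2P=2gJ-2J_t\sqrt P,\qquad \tau_r=J/\sqrt P .
\]
In this proof we evaluate $L$ at $\nu_*$. Then $H=j_\infty(z)+L$ is nondecreasing for $z>-1$, and $H'\le C\nu_*^8H$.

Consider the closed convex set of continuous pairs $(P,\tau)$ on $(-\infty,\lambda]$ with
\[
L^{0.01}\le P/H\le L^{-0.01},\qquad \tau\le0,\qquad |\nu(z,\tau)-\nu_*|\le1 .
\]
Let $\chi_0$ be a cutoff equal to $0$ on $(-\infty,-8]$ and to $1$ on $[-7,\infty)$. Map $(P,\tau)$ to
\[
\hat P(r)=2\int_{-\infty}^re^{2(r'-r)}\big(gJ-J_t\sqrt P\big)dr',\qquad
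\hat\tau(r)=-\int_r^\lambda\chi_0\Big(\frac{r'}{\nu_*^5}\Big)\frac{J}{\sqrt{\hat P}}\,dr',
\]
with coefficients evaluated at $(\sigma+e^{r'},\tau(r'))$. Since $J\approx H$ and $J_t\lesssim L$, we get $\hat P\approx H$.

Where $j_\infty\le\sqrt L$, it follows that $J/\sqrt{\hat P}\le L^{1/5}$. Where $j_\infty\ge\sqrt L$, (\ref{profile}) gives the sharper bounds $c\nu_*^{-8}j_\infty\le\hat P\le Cj_\infty$, and so
\[
c\sqrt{j_\infty}\le J/\sqrt{\hat P}\le C\nu_*^4\sqrt{j_\infty}.
\]
Now $\sqrt{j_\infty}\le e^{-\nu_*^2}$ everywhere, and $\sqrt{j_\infty}\ge ce^{-\nu_*^2}$ when $r\ge\lambda-\nu_*^{-4}$. (If $\lambda\le-\nu_*^5$, the latter holds for all $r$.) Therefore
\[
c\nu_*^{-4}e^{-\nu_*^2}\le|\hat\tau|+\sqrt{j_\infty}\le C\nu_*^9e^{-\nu_*^2}.
\]
So the set is mapped into itself, and its image satisfies (\ref{window}).

The $t$-derivatives of all the coefficients are $\cO(L)$. Hence differences satisfy
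\begin{equation}\label{lip}
\begin{aligned}
|\Delta\hat P|&\lesssim L^{0.99}\Big(\sup|\Delta\tau|+\sqrt H\sup\frac{|\Delta P|}{H}\Big),\\
|\Delta\hat\tau|&\lesssim\sqrt L\sup|\Delta\tau|+\sup\frac{|\Delta\hat P|}{\sqrt H}.
\end{aligned}
\end{equation}
In the norm $L^{1/4}\sup|P|/H+\sup|\tau|$, the map is a contraction with constant $L^{1/5}$. At its fixed point $P\approx H$, so the linearized map obeys (\ref{lip}) with $L$ in place of $L^{0.99}$.

By the implicit function theorem, the fixed point is smooth in $(\sigma,\lambda)$ at fixed $r-\lambda$. (Extend the coefficients smoothly past $t=0$.) By induction on the order, each derivative solves the linearized equation with a source whose components are $\lesssim H$ and $\lesssim1$. Its norm is thus $\lesssim1$. Substituting in the first line of (\ref{lip}), its $P$ component is $\lesssim H$. The differential equations then bound the $r$-derivatives. So $P=\cO(H)$ and $\tau=\cO(1)$.

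With one derivative $\delta$, the source has components $\lesssim L^{1+\kappa}$ and $\lesssim L^{1/2+\kappa}$. The same argument gives $\delta\tau=\cO(L^{\kappa+1/4})$ and $\delta P=\cO(L^{1+\kappa})$.

For $\partial_\lambda$ at fixed $r$, the source has norm $\lesssim1$, and it equals $(0,-\tau_r|_{r=\lambda})$ on $r\ge-7\nu_*^5$. So $\tau_\lambda$ is within $L^{1/6}$ of $-\tau_r|_{r=\lambda}$, and $\tau_r|_{r=\lambda}\approx e^{-\nu_*^2}\approx1$.

Finally, on $r\le-\nu_*^5$ the function $gJ$ changes by a factor $1+o(1)$. Hence $P=(1+o(1))gJ$ there. \qed

\medskip
We can solve $t=\tau(\sigma,\lambda,r)$ for $\lambda=\Lambda(\sigma,r,t)$. Indeed $\tau$ is decreasing in $\lambda$, it tends to $0$ as $z_*$ decreases to $\max(1,\sigma+e^r)$, and by (\ref{window}) it is less than $t$ when $\nu_*=\nu-1$. Lemma~\ref{traj} gives $\Lambda=\cO(1)$, $\Lambda_r=\cO(\sqrt H)$, $\Lambda_r\approx\sqrt H$ and $\delta\Lambda=\cO(L^{\kappa+1/4})$.

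Next we cut off the beginning of each trajectory. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. We declare that the particles at level $z$ at time $t$ have labels
\begin{equation}\label{labels}
\sigma=z-e^r\chi(r/\nu^5),\qquad \lambda=\Lambda(\sigma,r,t),\qquad r>-6\nu^5 .
\end{equation}
This moves each particle by $\cO(e^{-\nu^5/2})$. When $r\le-2\nu^5$, and at all earlier times, its level is exactly $\sigma$, and we say that it is \textbf{at rest}. The change of variables $(r,z,t)\leftrightarrow(\sigma,\lambda,r)$ is $\cO(1)$ in both directions. Since $\sigma$ and $\lambda$ are constant on a particle, we have, in the variables $(r,z,t)$,
\begin{equation}\label{jac}
\sigma_z\lambda_r-\sigma_r\lambda_z=\sigma_z\Lambda_r,\qquad \dot z\,\sigma_z\Lambda_r=\sigma_r\lambda_t-\sigma_t\lambda_r .
\end{equation}

We give the labels the mass $\rho\,d\sigma\,d\lambda$, where $\rho=\rho_1(\sigma)\rho_2(\nu_*)$ and
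\[
\rho_1(\sigma)=e^{-(\sigma+1/2)^{-3}}\ \ (\sigma>-\tfrac12),\qquad \rho_1(\sigma)=0\ \ (\sigma\le-\tfrac12),\qquad \rho_2(\nu)=L\,\ell_0^{\gamma(\nu)}.
\]
Here $\gamma$ is smooth and $1$-periodic, with values in $[0,1]$. It equals $1$ for $\dist(\nu,\Z)\le0.35$ and $0$ for $\dist(\nu,\Z)\ge0.4$. So the drainage almost stops when $\nu$ is near an integer. We say that a bound holds \textbf{in the pauses} if it holds on $\dist(\nu,\Z)\le c$ for every $c<1/3$. A change of $\nu$ of the size (\ref{window}) changes $L$, $\ell_0$ and $\rho_2$ by factors $\approx1$.

By (\ref{jac}), the flux of mass through level $z$, and its integral in time, are
\begin{equation}\label{flux}
Q(z,t)=\int\rho\,(\sigma_r\lambda_t-\sigma_t\lambda_r)\,dr,\qquad V(z,t)=\int_t^0Q(z,t')\,dt'.
\end{equation}

\begin{Lm}\label{fluxlem}
We have $Q=\cO(\rho_2)$, $\delta Q=\cO(L^{\kappa+5/4})$ and $V_z+j_\infty/4\ge0$. Where $z\ge0$ and $j_\infty\le\sqrt L$, we have $L\lesssim V_z+j_\infty/4$.
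\end{Lm}
Proof: The integrand in (\ref{flux}) is supported in an interval of length $C\nu^5$, and it depends on the profile only through $\Lambda$. This gives the first two bounds.

$V(z,t)$ is the mass below level $z$ at time $t$, minus the mass below level $z$ at time $0$. So $V_z$ is the difference of the two densities. The density at time $0$ vanishes for $z\le1$. For $z>1$ it is $\lesssim L(z,0)$, hence at most $j_\infty/4$.

Let $z\ge0$ and $j_\infty\le\sqrt L$, so that $z-1\le4\nu^{-4}$. The labels with $\sigma=z$ and $\nu+1\le\nu_*\le\nu+2$ are still at rest at time $t$, by (\ref{window}). This range contains an interval where $\gamma=0$. So their contribution to the density at time $t$ is $\gtrsim L$. \qed

\section{Jets}\label{sec:jets}

We now place the rising particles side by side, symmetrically about $x=0$.

The jets of generation $i$ will be a distance $b_i=\frac12 3^{-k_i}$ apart, where $k_i=\lceil100\,i^4/\log3\rceil$. Choose a smooth function $b(\nu)\approx L^{100}$, with $b=\cO(b)$, that equals $b_i$ on $[i+\frac18,i+\frac78]$.

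The particles on the axis of a jet of generation $i$ will end at the levels $z_*=Z_i(\sigma)$. For large $i$ we choose $Z_i$ on $[-\frac12,2]$ with these properties:
\begin{itemize}
\item $\sigma<Z_i\le\sigma+\frac32$, with equality on the right where $Z_i\le1+(i+\frac1{16})^{-2}$;
\item $Z_i'\ge i^{-4}$, and each derivative of $\log(Z_i-\sigma)$ is bounded by a power of $i$;
\item $\log(Z_i-\sigma)\le-i^6$ where $Z_i\ge1+(i-\frac1{16})^{-2}$.
\end{itemize}
For instance, let $Z$ be $\min(\sigma+\frac32,\,1+i^{-2}+i^{-4}\sigma)$ mollified at scale $i^{-5}$. Put $Z_i=\sigma+i^{-10}k(i^{10}(Z-\sigma))$, where $k$ is smooth, $0<k'\le1$, $k(a)=e^a/2$ for $a\le0$ and $k(a)=a$ for $a\ge1$.

We use the jet of generation $i$ only for $\nu>i-\frac13$. We also use a \textbf{model jet}, for which $Z_i$ is replaced by $\sigma+\frac32$. No constant below depends on $i$.

Put $\phi=\log(Z_i(\sigma)-\sigma)-\lambda$. The jet consists of the labels with $\sigma>-\frac12$ and $\phi\ge0$. Each side of it carries the mass $\tilde\rho\,d\sigma\,d\lambda$, where
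\[
\tilde\rho=W\,\vartheta(\nu_*^{10}\phi),\qquad W=b(\nu_*)\rho+\ell_0(\nu_*).
\]
Here $\vartheta$ is smooth and positive, $\vartheta(a)=a^{-1/2}$ for $a\le\frac12$, and $\vartheta(a)=1$ for $a\ge1$. The choice of $Z_i$ has four consequences.
\begin{itemize}
\item[(J1)] In the jet $\sigma+\frac12\ge\nu_*^{-2}$. Hence $W=\cO(W)$.
\item[(J2)] The jet has no labels with $\nu_*\le i-\frac1{16}$.
\item[(J3)] For $\nu_*\ge i+\frac18$, its labels and their masses are those of the model jet.
\item[(J4)] If $0\le\nu_*^{10}\phi\le2$, then $W\le2\ell_0(\nu_*)$. Indeed, either $\sigma+\frac12\le2\nu_*^{-2}$ or $|\nu_*-i|\le\frac18$.
\end{itemize}

The next lemma says that no particle on a curve $\phi=\mathrm{const}$ overtakes another one. This is where the unstable sign (\ref{G}) helps.

\begin{Lm}\label{order}
Along a curve $\phi=\mathrm{const}\ge0$, at a fixed time, $L\lesssim\partial z/\partial\sigma\lesssim L^{-1}$.
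\end{Lm}
Proof: We may ignore the cutoff in (\ref{labels}). Then $\partial z/\partial\sigma=1+e^r\partial r/\partial\sigma$, and $\partial r/\partial\sigma\lesssim1/\Lambda_r\lesssim L^{-1/2}$. This gives the upper bound.

Put $K=J\,\partial z/\partial\sigma$. Differentiating (\ref{ode}) gives $\ddot K=GK-g$. At the start of the trajectory $e^r$ is flat, so $K\approx J\gtrsim L$. At time $0$ we have $\partial z/\partial\sigma=1-e^{-\phi}+e^{-\phi}Z_i'\gtrsim1$, so again $K\gtrsim L$. At an interior minimum $K\ge g/G\gtrsim L$. \qed

\medskip
By (\ref{jac}), on a horizontal line $\phi_r=-\sigma_z\Lambda_r\,\partial z/\partial\sigma$. This is negative wherever $\phi\ge0$. Also $\phi<0$ when $\sigma$ is close to $-\frac12$. So the particles of the jet on that line form an interval $-6\nu^5<r\le r_0(z,t)$, possibly empty.

Put $s=\pm\sqrt\phi$, with one sign for each side. We place the particle with $s\ge0$ at
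\begin{equation}\label{F}
x=F=\frac1j\int_r^{r_0}\tilde\rho\,\sigma_z\Lambda_r\,dr'=\frac1j\int_0^s2|s'|\,\tilde\rho\,\Big(\frac{\partial z}{\partial\sigma}\Big)^{-1}ds',
\end{equation}
the integrals being taken at fixed $(z,t)$. The function $2|s|\tilde\rho$ is smooth, positive and even in $s$. So $F$ extends to a smooth, odd function of $s$ with $F_s>0$.

The particles fill a \textbf{strip} around the axis. The area form $dx\,dy=2|s|\tilde\rho\,ds\,d\sigma$ does not depend on time. Thus they define a smooth incompressible flow that convects $\theta=-\sigma$. Where they are at rest,
\begin{equation}\label{rest}
\theta=-z,\qquad \psi=x\,m_t+\sgn(x)\,\tilde Q(z,t).
\end{equation}
Here $\tilde Q$ is the integral (\ref{flux}) over $\phi\ge0$, with $\tilde\rho$ in place of $\rho$. We extend the flow outside the strip by (\ref{rest}), and regard that fluid as being at rest too. For the model jet, $\tilde Q-bQ$ is flat. This is because $\rho$ is flat where $\nu_*^{10}\phi\le2$ and where $b(\nu_*)\ne b(\nu)$.

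The horizontal scale of this flow is essentially the distance to the axis. Put
\[
\ell=(x^2+\ell_0^2)^{1/2},\qquad w=\ell\sqrt H .
\]
We work in a region $|x|\le L^k$ with $90<k<99$. A function of $(x,z,t)$ belongs to $\cS$ if, after applying any product of the operators $\ell\partial_x,\partial_z,\partial_t$, it is bounded by $C_\epsilon\ell^{-\epsilon}$ for every $\epsilon>0$. We write $a\simeq a'$ if $a/a'$ and $a'/a$ are bounded in that way. A function is \textbf{negligible} if it lies in $\ell^N\cS$ for all $N$. All ordinary derivatives of such a function are flat. Our flow satisfies (\ref{ode}) up to a negligible error.

\begin{Lm}\label{class}
(a) In the strip $w\simeq W$, so the strip lies in $|x|\le bL^{1/3}$. A function on the strip is in $\cS$ if and only if its derivatives in $(s,\sigma,r)$ are bounded by $C_\epsilon\ell^{-\epsilon}$.

(b) Put $W_0=b\rho_1(z)\rho_2(\nu)+\ell_0$. Each derivative of $\tilde Q$ is at most $C_\epsilon W_0^{1-\epsilon}$. Where the fluid is at rest, $W_0\le C_\epsilon w^{1-\epsilon}$.

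(c) $D$ is a combination of $\ell\partial_x,\partial_z,\partial_t$ with coefficients in $L^{-1}\cS$.

The derivative $\delta$ multiplies the bounds on $\tilde Q$, on these coefficients and on the change of variables by $L^\kappa$.
\end{Lm}
Proof: On a horizontal line $\sigma$ is nondecreasing in $|s|$, and $W\approx b\rho_1(\sigma)\rho_2(\nu)+\ell_0$. So the values of $W$ under the integral (\ref{F}) are $\lesssim$ its value at the endpoint.

Call a bound \emph{crude} if it holds up to a power of $L$, which may depend on the number of derivatives. The map $(s,\sigma,r)\mapsto(s,z,t)$ is $\cO(1)$. Its Jacobian is $\tau_r\,\partial z/\partial\sigma\gtrsim L^{3/2}$, so its inverse has crudely bounded derivatives. Also $2|s|\tilde\rho\approx W$. By the second integral in (\ref{F}), the derivatives of $F$ in $(s,z,t)$ are crudely bounded by $W$, and $F_s$ is crudely bounded below by $W$. The same lower bound holds for $\ell$: use (J4) if $|s|\le\nu_*^{-5}$, and integrate $F_s$ otherwise.

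Suppose $W\le\sqrt{\ell_0}$. Then $\ell\le\ell_0^{1/3}$, so $\ell^{-\epsilon}$ absorbs every power of $L$. This proves (a) in that case.

Suppose $W\ge\sqrt{\ell_0}$, and use the first integral in (\ref{F}). Split it smoothly at $\nu_*^{10}\phi\in[1,2]$. By (J4), the part near the axis is a function of $(z,t)$ that is crudely bounded by $\ell_0$. By (J1), the other part is $\cO(W/\sqrt H)$ in $(r,z,t)$. Hence
\[
F=\cO(W/\sqrt H),\qquad |F_r|\approx W/\sqrt H .
\]
Integrating $F_r$ over a short interval gives $\ell\approx W/\sqrt H$. Thus the frames $(\ell\partial_x,\partial_z,\partial_t)$ and $(\partial_r,\partial_z,\partial_t)$ are related by matrices that are $\cO(1)$ in both directions. Here $|s|\approx1$, so we may pass on to $(s,\sigma,r)$. This proves (a).

The same splitting gives the bound on $\tilde Q$. If a horizontal line meets the strip, then its particles at rest in the strip have $W\approx W_0$, and the points outside have larger $w$. If it misses the strip, then $z+\frac12\le2\nu^{-2}$ or $|\nu-i|<\frac13$, so $W_0\le2\ell_0$. This proves (b).

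In the strip $D=\tau_r^{-1}\partial_r$ at fixed $(s,\sigma)$. Outside, $D=\partial_t-j^{-1}(xj_t+\sgn(x)\tilde Q_z)\partial_x$. This gives (c). The last assertion follows by applying $\delta$ to the same formulas, using Lemma~\ref{traj} and $\delta j=\cO(L^\kappa H)$. \qed

\section{Pressure}\label{sec:pres}

The flow just built ignores the horizontal momentum equation. We correct it by moving the particles slightly. By a \textbf{weight} we mean $\omega=L^Nw^n$ with $n\ge0$.

\begin{Lm}\label{green}
There is a linear operator $\cG$ that preserves evenness in $x$ and each class $\omega\cS$, with the following properties.

(a) $\cG h$ vanishes at $t=0$, and $(D^2-G)\cG h-h$ is negligible. If $h$ vanishes at $t=0$, then $\cG(D^2-G)h-h$ is negligible too.

(b) The value of $\cG h$ at a point depends only on $h$ along an arc of the particle path, on which $\nu$ changes by $o(1)$. If $|x|\ge b/10$, then $x$ changes by $o(|x|)$ on that arc.

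(c) If $h\in\omega\cS$ and $\delta h\in L^\kappa\omega\cS$, then $\delta(\cG h)\in L^\kappa\omega\cS$.
\end{Lm}
By (b), each use of the lemma shrinks the region of validity by an arbitrarily small amount. We leave room for this below.

\medskip
\noindent Proof: We attach arcs to points in two ways.

If the point is in the strip and $r\ge-4\nu^5$, take the arc $-5\nu_*^5\le r\le\lambda$ of its trajectory. By Lemma~\ref{class}(a), $w$ is constant on it up to $\simeq$.

If $r\le-3\nu^5$, or if the point is outside the strip, put $t_0=c\nu^5\sqrt J$. Take the time interval $[t-t_0,t+t_0]$ when $|t|\ge t_0$, and $[t-t_0,0]$ when $|t|\le2t_0$. For small $c$ the particle stays at rest, by the last statement of Lemma~\ref{traj}.

On such an arc $J$ changes by a factor $1+o(1)$, and $e^{-\nu^2}$ changes by at most a power of $\nu$. To see the latter, note that $t_0\le C\nu^5e^{-\nu^2}$, and that $t_0\ge e^{-\nu^2}/4$ forces $\sqrt{j_\infty}\ge c'\nu^{-5}e^{-\nu^2}$. So $W_0$ is constant up to $\approx$. Also $t_0\approx1$ when $|t|\le2t_0$. By (\ref{rest}), the arc is given by
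\[
j(z,t')\,x(t')=j(z,t)\,x-\sgn(x)\int_t^{t'}\tilde Q_z .
\]
Lemma~\ref{class}(b) shows that $x(t')\in\ell\cS$. Exchanging the two times, we see that $\ell$ is constant on the arc up to $\simeq$. The same formula gives (b).

Parametrize each arc by $a\in[0,1]$, linearly in $r$ for the first kind and linearly in time for the second. On it we solve $(D^2-G)\zeta=h$ with zero boundary values, that is
\[
\zeta_{aa}-\frac{t_{aa}}{t_a}\zeta_a-t_a^2G\,\zeta=t_a^2h,\qquad \zeta(0)=\zeta(1)=0 .
\]
As functions of $a$ and of the base point, the coefficients are in $\cS$, the right side is in $\omega\cS$, and $t_a^2G\simeq1$. The maximum principle bounds $\zeta$. Interpolation and the equation then bound $\zeta_a$ and $\zeta_{aa}$. Derivatives with respect to the base point, or with respect to the profile, solve the same boundary value problem with sources already estimated. So the value of $\zeta$ at the base point belongs to $\omega\cS$, and satisfies (c). We define $\cG h$ by combining these values with a partition of unity in $r/\nu^5$ and $t/t_0$.

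Consider two of these arcs through a point. Each end of their intersection either lies at $t=0$, or is separated from the point by a time $c'\nu^5\sqrt J$ spent at rest. There $G\ge c'/J$. Comparison with exponentials shows that the two solutions differ at the point by $O(e^{-c''\nu^5})$. The same comparison applies to any solution that is bounded by a power of $1/\ell_0$ and vanishes at $t=0$.

Thus along each particle path $\cG h$ is locally within $O(e^{-c''\nu^5})$ of an exact solution. All derivatives involved are bounded by powers of $1/\ell_0$, and $e^{-c''\nu^5}$ is smaller than every power of $\ell_0$. Interpolation now gives both statements in (a). \qed

\medskip
Let $\zeta\in w\cS$ be even in $x$. Define $Y$ by $R(Y)=R(y)+\zeta$. Since $\partial_y=j^{-1}\partial_z$ costs only a factor $L^{-1}$, we may use $(x,Y,t)$ as coordinates. In these coordinates put
\[
X=\int_0^xy_Y\,dx,\qquad q=\int_0^xy_Y\,D^2X\,dx,\qquad \Pi(\zeta)=\frac{q_Y-X_Y\,D^2X}{R'(Y)} .
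\]
Then $dX\wedge dY=dx\wedge dy$. Moving each particle from $(x,y)$ to $(X,Y)$ therefore gives a new incompressible flow that convects $\theta$. Its material derivative is still $D$.

With the pressure $-\int AR'\,dY-q$, the first equation of (\ref{model}) holds exactly. The second holds with the force
\[
\cE(\zeta)=D^2R(Y)-A(Y,t)-g(Y)\theta-\Pi(\zeta).
\]

\begin{Lm}\label{correct}
There is an even $\zeta\in w\cS$, vanishing at $t=0$, such that $\cE(\zeta)$ is negligible. Suppose that $\zeta'\in w\cS$ also vanishes at $t=0$, and that $\cE(\zeta')\in\omega\cS$ on some intervals of $\nu$. Then $\zeta-\zeta'\in\omega\cS$ on slightly smaller intervals.
\end{Lm}
Proof: Up to a negligible term, $\cE(\zeta)=(D^2-G)\zeta-\cN(\zeta)$. Here $\cN$ is the sum of $\Pi$ and the quadratic Taylor remainder of $A+g\theta$.

Each of $D$ and $\partial_Y$ costs a factor $L^{-1}$, and $\int_0^x$ maps $\omega\cS$ to $\ell\omega\cS$. Hence $X\in\ell\cS$ and
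\[
\Pi(\zeta)\in L^{-3}\ell^2\cS\subset w\cS .
\]
A change of $\zeta$ in $\omega\cS$ changes $X$ by an element of $L^{-1}\ell\omega\cS$. It changes $\Pi$ by an element of $L^{-4}\ell^2\omega\cS$, and the Taylor remainder by an element of $L^{-2}w\omega\cS$. Since $\ell\sqrt L\le w\le\ell\le2L^{90}$, it changes $\cN$ by an element of $w^{1/2}\omega\cS$.

Put $\zeta_0=0$ and $\zeta_{n+1}=\cG\cN(\zeta_n)$. Then $\zeta_{n+1}-\zeta_n\in w^{1+n/2}\cS$. Take $\zeta$ to be an asymptotic sum of these differences.

For the second statement, Lemma~\ref{green} gives $\zeta-\zeta'=\cG(\cN(\zeta)-\cN(\zeta'))$ modulo $\omega\cS$. Each use of this identity gains a factor $w^{1/2}$, so we reach $\omega\cS$ in finitely many steps. \qed

\medskip
From now on a jet means the corrected flow, and $x$ denotes its horizontal coordinate. For $|x|\ge bL^{1/4}$, its level curve $\theta=-z$ is a graph $y=M(x,z,t)$. Let $\Psi(x,z,t)$ be the value on that graph of the stream function, normalized to vanish on the axis. Then $M$ is even, $\Psi$ is odd, and (\ref{conv}) becomes
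\begin{equation}\label{graph}
M_t=\Psi_x,\qquad u=-\Psi_z/M_z .
\end{equation}
In this region $\ell^{-\epsilon}$ is a small power of $L$. So we return to the notation $\cO$, counting $x\partial_x$ among the derivatives.

The new stream function is $\int_0^xy_Y\,DY\,dx$. Comparing with (\ref{rest}), we see that if $\zeta\in L^Nw\cS$, then
\begin{equation}\label{out}
M-m=\cO(L^N|x|),\qquad \Psi-xm_t-\sgn(x)\tilde Q=\cO(L^{N-2}x^2).
\end{equation}
For the model jet define $\alpha(z,t)$ and $\beta(z,t)$ by
\begin{equation}\label{ab}
M=m+\alpha,\qquad \Psi=b\,(\tfrac12m_t+Q+\beta)\qquad\mbox{at }x=b/2 .
\end{equation}

\begin{Lm}\label{props}
(a) $\alpha,\beta=\cO(L^{90})$, and $\alpha$ vanishes at $t=0$. If the profile changes by $\cO(L^{1+\kappa})$, then $\alpha$ and $\beta$ change by $\cO(L^{90+\kappa})$.

(b) For $\nu\ge i+\frac15$, the jet of generation $i$ differs negligibly from the model jet.

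(c) If $m_t=\cO(L^N)$ in the pauses, then (\ref{out}) holds there for every jet, and $\alpha,\beta=\cO(L^{N+1})$ there.

(d) Suppose $m_t=0$ for $|\nu-i|\le0.3$. Then for $i-0.28\le\nu\le i-\frac18$, the level curves of the jet of generation $i$ are graphs across the axis as well, and $M-m$ and $\Psi$ are flat with all ordinary derivatives.
\end{Lm}
Proof: The first part of (a) is (\ref{out}) with $N=0$, together with $\zeta=0$ at $t=0$. By Lemmas~\ref{class} and~\ref{green}(c) and induction, $\delta\zeta_n\in L^\kappa w\cS$. So the second part of (a) holds with $\zeta_n$ in place of $\zeta$. For large $n$ that replacement costs only $\cO(L^{90+\kappa})$.

Part (b) follows from (J3) and Lemma~\ref{correct}.

In the pauses $\tilde Q$ is flat, and the strip lies in $\ell\le\sqrt{\ell_0}$, where $\cS=L^N\cS$. So under the hypothesis of (c), the uncorrected flow has $u\in L^{N-1}\ell\cS$. Hence $\cE(0)\in L^Nw\cS$, and we apply Lemma~\ref{correct} with $\zeta'=0$.

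In (d) the strip is empty, by (J2). The uncorrected flow is then motionless and $\cE(0)=0$. So $\zeta$ is negligible. \qed

\section{Matching}\label{sec:match}

The reflection $(y,\theta,R)\mapsto(-y,-\theta,-R)$ preserves the form of (\ref{model}). It turns our construction into a construction of descending jets. We mark ascending and descending jets by $+$ and $-$. Each kind has its own profile $m^\pm$. Fluxes are counted upward for both, so (\ref{ab}) holds for both. The last bound of Lemma~\ref{fluxlem} holds for $V^-$ where $z\le0$.

\begin{Lm}\label{match}
There are profiles $m^\pm$ with the following properties.

(a) $m^\pm_t=0$ for $\dist(\nu,\Z)\le0.3$, and $m^+-m^-$ is flat there.

(b) For $i+\frac15\le\nu\le i+\frac45$ and $b_i/4\le x\le3b_i/4$, the model jets have flat differences
\[
M^+(x,z,t)-M^-(x-b_i,z,t),\qquad \Psi^+(x,z,t)-\Psi^-(x-b_i,z,t).
\]
\end{Lm}
Proof: We first match the jets at the midpoint. Given profiles $m^\pm$, put
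\begin{equation}\label{map}
\hat m^\pm=m_\infty+V^++V^-+\int_t^0(\beta^++\beta^-)\,dt'\mp\tfrac12(\alpha^+-\alpha^-).
\end{equation}
By Lemmas~\ref{fluxlem} and~\ref{props}(a), these are again profiles. The same lemmas show that a change $\cO(L^{1+\kappa})$ in $m^\pm$ produces a change $\cO(L^{1+\kappa+1/4})$ in $\hat m^\pm$.

Iterate (\ref{map}) from any pair, and take an asymptotic sum of the successive differences. We obtain profiles for which $\hat m^\pm-m^\pm$ is flat. By (\ref{ab}), this implies that
\begin{equation}\label{mid}
M^+-M^-\quad\mbox{and}\quad\Psi^++\Psi^-\quad\mbox{are flat at }x=b/2 .
\end{equation}

In the pauses $Q^\pm$ is flat. If $m^\pm_t=\cO(L^N)$ there, then Lemma~\ref{props}(c) and (\ref{map}) give $m_t^\pm=\cO(L^{N+1})$. So $m_t^\pm$, $\alpha^\pm$ and $m^+-m^-$ are flat in the pauses. Add to $m^\pm$ the flat function $\int_t^0\chi_1m^\pm_t\,dt'$, where $\chi_1(\nu)$ is $1$ for $\dist(\nu,\Z)\le0.3$ and $0$ for $\dist(\nu,\Z)\ge0.32$. This gives (a), and (\ref{mid}) still holds.

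It remains to spread (\ref{mid}) away from the midpoint. We work on $i+\frac18<\nu<i+\frac78$ and $b/5<x<4b/5$, with $b=b_i$ and with the descending jet centered at $x=b$. In the variables $(x,z,t)$ we have $D=\partial_t+u\partial_x$. Put $E=D^2R(M)+g(M)z$. For each jet, (\ref{model}) says that $Du\,dx+E\,dR(M)$ is closed up to a flat error. That is,
\[
E_x\,\partial_zR(M)-E_z\,\partial_xR(M)=\partial_zDu+\mbox{flat}.
\]
By (\ref{graph}), $M_z^{-1}\partial_x$ commutes with $D$. So $\xi=M_z^{-1}\partial_xR(M)$ satisfies
\begin{equation}\label{xi}
D^2\xi-\frac{g+\partial_zD^2R(M)}{\partial_zR(M)}\,\xi=\frac{\partial_zDu}{M_z\,\partial_zR(M)}+\mbox{flat},
\end{equation}
and $\xi=0$ at $t=0$.

By (\ref{out}) we have $u=\cO(b)$ and $\xi=\cO(L^{-1})$. Also, for the ascending jet, the operator on the left of (\ref{xi}) differs from the operator of Lemma~\ref{green} by one with coefficients $\cO(bL^{-3})$, when written in terms of $b\partial_x$ and $\partial_t$.

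Let $\Delta$ denote the difference between the two jets. Suppose $\Delta M=\cO(L^N)$, which is true for $N=1$. By (\ref{graph}) and (\ref{mid}),
\[
\Delta\Psi=\cO(bL^N),\qquad \Delta u=\cO(bL^{N-1}),\qquad \Delta\xi=\cO(L^{N-1}/b).
\]
Subtracting the two equations (\ref{xi}), we find that the operator of Lemma~\ref{green} sends $\Delta\xi$ to $\cO(L^{N-4})$. That lemma gives $\Delta\xi=\cO(L^{N-4})$, hence $\partial_x\Delta R(M)=\cO(L^{N-4})$. Integrating from the midpoint gives $\Delta M=\cO(bL^{N-4})=\cO(L^{N+1})$. By induction $\Delta M$ and $\Delta\Psi$ are flat. \qed

\section{Formation of the Front}\label{sec:front}

\begin{Thm}\label{main}
Consider the Boussinesq, Euler or MHD system, and let an integer $n\ge0$ and $\varepsilon>0$ be given. There are a smooth steady state of the unforced system, and a force $\mathbf f$ that is $C^\infty$ in space and time for $-1\le t\le0$, with $\|\mathbf f\|_{C^n}\le\varepsilon$, such that the following holds. The solution that starts from the steady state at $t=-1$ is smooth for $t<0$, and it forms a \textbf{jump front} at $t=0$.
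\end{Thm}
Proof: Take the profiles of Lemma~\ref{match} and a large integer $i_0$. At each point $a\in b_i\Z$ of $\R/\Z$, with $i\ge i_0$, we center a jet. Its generation is the least such $i$. It ascends if $a/b_i$ is even and descends if $a/b_i$ is odd. This rule does not depend on $i$, because $b_i/b_{i+1}$ is odd. Let $M_a,\Psi_a$ describe its level curves.

Let $\bar m(z)$ be the value of $m^+$ on $|\nu-i_0|\le0.3$, where it does not depend on $t$. For larger $|z|$ it continues smoothly as $m_\infty$.

\emph{Gluing.} Take a partition of unity $\chi_i(\nu)$, $i\ge i_0-1$, that passes from $\chi_{i-1}$ to $\chi_i$ in the interval $(i-\frac14,i-\frac15)$. Take an even cutoff $\chi_2$, equal to $1$ on $[-\frac13,\frac13]$ and supported in $[-\frac23,\frac23]$, whose integer translates add up to $1$. Put
\begin{gather*}
\varphi_a=\sum_{i\ge i_0,\ a\in b_i\Z}\chi_i(\nu)\,\chi_2\Big(\frac{x-a}{b_i}\Big),\\
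M=\chi_{i_0-1}\bar m+\sum_a\varphi_aM_a,\qquad \Psi=\sum_a\varphi_a\Psi_a .
\end{gather*}

Consider the window $i-\frac15\le\nu\le i+\frac78$. Only $\chi_i$ and $\chi_{i+1}$ are present. The jets of generation $i+1$ are graphs everywhere, by Lemma~\ref{props}(d). Within $b_{i+1}/3$ of a point $a\in b_i\Z$ we have $\varphi_a=1$, and there we use the jet itself in place of the graphs. Since $b_{i+1}$ is much larger than $bL^{1/4}$, the two descriptions overlap and agree.

Wherever two pieces are mixed, their difference is flat. For $\dist(\nu,\Z)\le0.28$ this follows from Lemma~\ref{match}(a) and Lemma~\ref{props}(c),(d). For the other values of $\nu$ it follows from Lemma~\ref{match}(b) and Lemma~\ref{props}(b). So by (\ref{graph}), the error $e=M_t-\Psi_x$ is flat. It vanishes where only one piece is present, and we extend it by zero through the jets.

\emph{Exact convection.} Let $I$ be an interval between consecutive points of $b_i\Z$. Let $\varphi_I$ be a rescaled symmetric bump of integral one, supported in its middle third. For $i=i_0-1$ use instead the single interval $I=\R/\Z$, with $\varphi_I=1$. Put
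\begin{gather*}
\eta_I(z,t)=\int_t^0\!\int_Ie\,dx\,dt',\qquad M_1=\sum_i\chi_i(\nu)\sum_I\eta_I\varphi_I,\\
\Psi_1=\int_0^x(e+\partial_tM_1)\,dx ,
\end{gather*}
where the inner sum runs over the intervals of generation $i$. These functions are flat, and $(M+M_1)_t=(\Psi+\Psi_1)_x$.

The quantity $\eta_I$ is additive in $I$. So in the window above, $\int_IM_1\,dx=\eta_I$ for each interval of generation $i$, and therefore $\int_I(e+\partial_tM_1)\,dx=0$. It follows that $\Psi_1$ is periodic, and that $M_1$ and $\Psi_1$ vanish within $b_{i+1}/3$ of $b_i\Z$.

Thus the jets and the graphs $(M+M_1,\Psi+\Psi_1)$ fit together into an exact solution $(\theta,\psi)$ of (\ref{conv}). It is smooth wherever $\nu$ is finite, that is, for $(y,t)\ne(0,0)$. The function $\theta$ is even in $x$, and $\psi$ is odd.

For $\nu\le i_0-\frac14$ we have $\psi=0$, and $\theta$ depends only on $y$. This covers all $(y,t)$ outside a small neighborhood of $(0,0)$. We extend $\theta$ to the whole domain as a smooth function of $y$. For Boussinesq we give it mean zero. In the other two cases we make the swirl, or the magnetic field, vanish smoothly outside a cylindrical shell. The state at $t=-1$ is then steady.

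\emph{The force.} Define $h$ by
\[
d\big(Du\,dx+(D^2R-g\theta)\,dR\big)=h\,dx\wedge dy .
\]
For each jet $h$ is negligible, by Lemma~\ref{correct}. Elsewhere we have made only flat changes to the graphs of a jet or of a steady state, and $M_z\gtrsim L$ there. So every derivative of $h$ in $(x,y,t)$ is $O(L^N)$ for all $N$, with constants independent of $i_0$. Also $h$ is odd in $x$, and it vanishes for $\nu\le i_0-\frac14$.

Let $f$ be the function of mean zero in $x$ with $R'f_x=h$. It extends smoothly to $(y,t)=(0,0)$, where it vanishes to infinite order. Its $C^n$ norm tends to zero as $i_0\to\infty$.

The form $Du\,dx+(D^2R-g\theta-f)\,dR$ is closed. Its period in $x$ is zero, because $Du$ is odd. So it equals $-dp$, and this is (\ref{model}). For Boussinesq, $p$ is also periodic in $y$, because $Dv$, $\theta$ and $f$ have mean zero.

\emph{The front.} In the uncorrected jets, $u\in L^{-1}\ell\cS$ and $|v|\le|m_t|+C\sqrt P$ up to a negligible term, with $P\le C(j_\infty+\sqrt L)$. The later corrections to the velocity are $O(L)$. So $(u,v)\to0$ uniformly as $(y,t)\to(0,0)$, and the velocity $(u,v)$ is continuous up to $t=0$.

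At $t=0$ the corrections $\zeta$ and $M_1$ vanish, and $m^\pm=m_\infty$. Hence, outside the strips,
\[
\theta(x,y,0)=-m_\infty^{-1}(y)\qquad(y\ne0).
\]
In the $i$-th window, the strips lie over a set of $x$ of measure at most $e^{-i^4/4}$, by Lemma~\ref{class}(a). These measures are summable. So almost every vertical line meets the strips in only finitely many windows, and on such a line the formula holds for all small $y\neq0$. Since $m_\infty^{-1}(y)\to\pm1$ as $y\to0^\pm$, we obtain (\ref{jump}). \qed

\begin{Rem}\rm
On almost every vertical line, the level curves $\theta=\pm1$ are at distance at most $\exp(-\frac12\log^2|t|)$ when $t$ is close to $0$. So $\sup|\nabla\theta|$ grows faster than every power of $1/|t|$.
\end{Rem}

\begin{Rem}\rm
The steady state depends on $n$ and $\varepsilon$, and we make no claim of stability. The proof leaves open whether a jump front can form with $\mathbf f=0$, and whether two graphs can collapse over a whole interval as in \cite{CF}. It does not cover the quasi-geostrophic equation or planar MHD.
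\end{Rem}

\begin{thebibliography}{99}

\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Boussinesq equations with smooth forcing, preprint (2026).

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{AS} A. Arakawa and W. H. Schubert, Interaction of a cumulus cloud ensemble with the large-scale environment, Part I, J. Atmos. Sci. 31 (1974).

\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, Comm. Math. Phys. 94 (1984).

\bibitem{B1} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, J. Amer. Math. Soc. 2 (1989).

\bibitem{B2} Y. Brenier, Generalized solutions and hydrostatic approximation of the Euler equations, Physica D 237 (2008).

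\bibitem{CKS} R. E. Caflisch, I. Klapper and G. Steele, Remarks on singularities, dimension and energy dissipation for ideal hydrodynamics and MHD, Comm. Math. Phys. 184 (1997).

\bibitem{CH} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data, I: Analysis, and II: Rigorous numerics.

\bibitem{CHX} X. Chen, H. Hou and Xiang, On finite-time blow-up of the 2D inviscid Boussinesq equations, preprint (2026).

\bibitem{CF} D. C\'ordoba and C. Fefferman, Scalars convected by a 2D incompressible flow, arXiv:math/0101244.

\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force, arXiv:2505.20988.

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.

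\bibitem{DY} M. Dai and X. Yang, Finite-time blowup for 3D ideal magnetohydrodynamics system, arXiv:2612.33520.

\bibitem{ES} W. E and C.-W. Shu, Small-scale structures in Boussinesq convection, Phys. Fluids 6 (1994).

\bibitem{EP} T. M. Elgindi and F. Pasqualotto, From instability to singularity formation in incompressible fluids, preprint (2023).

\bibitem{KM} R. V. Kohn and S. M\"uller, Surface energy and microstructure in coherent phase transitions, Comm. Pure Appl. Math. 47 (1994).

\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, preprint (2026).

\bibitem{Pa} E. N. Parker, Spontaneous Current Sheets in Magnetic Fields, Oxford University Press (1994).

\bibitem{PS} A. Pumir and E. D. Siggia, Development of singular solutions to the axisymmetric Euler equations, Phys. Fluids A 4 (1992).

\bibitem{SW} A. Sarria and J. Wu, Blowup in stagnation-point form solutions of the inviscid 2d Boussinesq equations, J. Differential Equations 259 (2015).

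\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.

\end{thebibliography}

\end{document}
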